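\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Fac}{Fac}
\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\gldim}{gl.dim}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\wt}{\widetilde}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

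\title{Decidability of the theory of modules over finite rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which finite rings have a decidable theory of modules. They are the rings whose modules do not encode vector spaces with five subspaces. Equivalently, every finite module is a direct summand of a generator-cogenerator whose endomorphism ring has global dimension at most three. This answers a problem of McKenzie and Valeriote and, for algebras over finite fields, proves Prest's conjecture that decidability is equivalent to tameness.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

For which rings $R$ is the first order theory $T_R$ of $R$-modules decidable? For Pr\"ufer domains the answer is known. The cases of infinite residue fields and of dense value groups were treated in \cite{GLPT} and \cite{GLT}, and Gregory \cite{G2} then found necessary and sufficient conditions in general. The present paper answers the question for finite rings, commutative or not.

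Finite rings have a special place in the subject. McKenzie and Valeriote \cite[Corollary 14.2]{MV} associate effectively with each finite algebraic structure of finite signature a finite ring $R$, in such a way that the variety generated by the structure is decidable exactly when $T_R$ is. They ask for a description of the finite rings with decidable $T_R$ \cite[p.~194, Problem 2]{MV}. For algebras over a field the expected answer is Prest's conjecture \cite{Pr88}: $T_R$ should be decidable if and only if $R$ is tame. Over suitable fields, decidability has been proved for tame hereditary algebras and for tubular algebras (see \cite{G1}), and undecidability for finitely controlled wild algebras \cite{GP}. Puninski and Toffalori \cite{PT} proved undecidability for the finite commutative rings which are wild in the sense of Klingler and Levy, and decidability for some of the others.

A general answer meets two obstacles. First, a finite ring need not contain a field, so Drozd's tame-wild theorem \cite{Dr} is unavailable. Even where it applies, it describes only the finite-dimensional modules. Second, the Baur--Monk invariants can be finite and greater than $1$. As in \cite{GLT}, it is therefore not enough to decide inclusions between basic open subsets of the Ziegler spectrum.

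Our characterization uses the following notion. A \emph{system} is a finite $\F_p$-vector space with five distinguished subspaces. A class $\cC$ of finite modules over a finite ring is \emph{wild} if, for some prime $p$, there are $\F_p$-vector space valued functors $G\supseteq G_1,\dots,G_5$, given by pairs of pp-formulae, and an integer $c\geq1$ with this property: for every system $S$ there is $X\in\cC$, of length $O(\dim S)$, such that
\[(G(X);G_1(X),\dots,G_5(X))\cong S^c .\]
A finite ring is wild if the class of all its finite modules is.

\medskip\noindent
\textbf{Theorem \ref{main}.} \textit{For a finite ring $R$ the following are equivalent.}
\begin{enumerate}
\item \textit{$T_R$ is decidable.}
\item \textit{$R$ is not wild.}
\item \textit{Every finite $R$-module is a direct summand of a finite generator-cogenerator $Z$ with $\gldim\End_R(Z)\leq3$.}
\end{enumerate}

\medskip
For algebras, these conditions agree with the classical notion of tameness, in which we include finite representation type.

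\medskip\noindent
\textbf{Theorem \ref{prest}.} \textit{Let $R$ be a finite-dimensional algebra over a finite field $F$. Then $T_R$ is decidable if and only if $R\otimes_F\overline F$ is tame.}

\medskip
For arbitrary finite rings we also obtain a counting test: $T_R$ is decidable whenever there are only $2^{o(n^2)}$ modules of length $n$ (Corollary \ref{count}). We do not give an algorithm recognizing wild rings from their multiplication tables.

Condition (3) says that Iyama's invariant $|r_R|$ is at most $3$. Iyama \cite{Iy} proved this for tame hereditary and tame concealed algebras, and our way of enlarging $Z$ by stages is close to his rejective chains. Chen, Chen, Wen and Xia \cite{CCWX} recently showed that a tame algebra over an algebraically closed field has at least one generator-cogenerator $Z$ with $\gldim\End(Z)\leq3$. Their method is to show that the radical generates only finitely many indecomposables, by bounding the last radical layer. Lemma \ref{radicals} follows that idea. We need it without a base field, and for classes of modules that are not closed under quotients, so the bound has to be proved differently.

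Section \ref{prel} collects background. In \S\ref{wild} we prove that (1) implies (2), and in \S\ref{hered} that (3) implies (1). The finite invariants are handled there. Section \ref{prep} prepares for the implication from (2) to (3), which is proved in \S\ref{mainsec}. Our general references are \cite{Pr88} and \cite{Pr09} for the model theory of modules and \cite{ARS} for Artin algebras.

\section{Preliminaries}\label{prel}

A finite ring is the product of its primary components. Its modules, their Baur--Monk invariants and the three conditions of Theorem \ref{main} all decompose accordingly. So we fix a prime $p$ and assume that every finite ring has characteristic a power of $p$.

Modules are right modules, and they are \emph{finite unless called arbitrary}. We write $\md\Gamma$ for the category of finite $\Gamma$-modules, $\len X=\log_p|X|$, $D=\Hom_\Z(-,\mathbb Q/\Z)$, and $\tau$ for the Auslander--Reiten translate. The classes $\add M$ and $\Fac M$ consist of the direct summands and of the quotients, respectively, of finite powers of $M$. A torsion class is a class closed under quotients and extensions, and a torsion-free class is one closed under submodules and extensions.

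A \emph{brick} is a module whose endomorphism ring is a field. Given pairwise Hom-orthogonal bricks $W_1,\dots,W_m$, the modules filtered by them form an exact abelian subcategory $\Filt(W_1,\dots,W_m)$ whose simple objects are the $W_j$ \cite{Ri}.

A functor on $\md\Gamma$ is \emph{definable} if its underlying functor to abelian groups is given by a pp-pair, or equivalently is finitely presented.

\begin{fact}[{\cite[Chapters 10 and 18]{Pr09}}]\label{functors}
Definable functors are closed under finite direct sums, kernels, cokernels, composition and $F\mapsto DFD$. They include $\Hom(M,-)$, $\Ext^1(M,-)$, $-\otimes M$ and, for indecomposable $M$, the radical $\rad(M,-)$. A definable functor $F$ extends to arbitrary modules and commutes with direct sums. From a pp-pair for $F$ one can compute finite modules $A_0,A_1,A_2$ and an exact sequence
\[0\to\Hom(A_2,-)\to\Hom(A_1,-)\to\Hom(A_0,-)\to F\to0 .\]
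\end{fact}

Say that $\cC\subseteq\md\Gamma$ \emph{covers} $\cC'\subseteq\md\Lambda$ if there is a definable $F:\md\Gamma\to\md\Lambda$ such that each $Y\in\cC'$ is isomorphic to $F(X)$ for some $X\in\cC$ of length $O(\len Y)$. A class covering a wild class is wild. Also $\cC$ is wild if and only if $D\cC$ is: use the functors $DGD\supseteq D(G/G_i)D$.

For a system $S=(L;L_1,\dots,L_5)$ we always choose a free abelian group $\wt L$ with $\wt L/p\wt L=L$ and direct summands $\wt L_i$ lifting the $L_i$. Tensor products with these groups are over $\Z$.

\begin{fact}[{\cite[Chapter IV]{ARS}}]\label{AR}
Let $P_1\to P_0$ be a projective presentation of $N$. The cokernel of $\Hom(P_0,Y)\to\Hom(P_1,Y)$ contains $\Ext^1(N,Y)$ and has $D\Hom(Y,\tau N)$ as a direct summand, naturally in $Y$. It equals $D\Hom(Y,\tau N)$ if the presentation is minimal. In particular $\Hom(Y,\tau N)=0$ implies $\Ext^1(N,Y)=0$, and
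\[\theta_N(Y)=\len\Hom(N,Y)-\len\Hom(Y,\tau N)\]
is additive on short exact sequences.
\end{fact}

A module $C$ is \emph{$\tau$-rigid} if $\Hom(C,\tau C)=0$.

\begin{fact}[\cite{AS,Sm,HR}]\label{tilt}
A $\Gamma$-module $C$ is $\tau$-rigid if and only if $\Ext^1(C,\Fac C)=0$. In that case $\Fac C=\Fac U$ for a tilting module $U$ over $\Gamma/\ann C$ with $C\in\add U$. If $\Lambda=\End U$, then $\Hom(U,-)$ and $-\otimes_\Lambda U$ are inverse exact equivalences between $\Fac C$ and a torsion-free class of $\Lambda$-modules containing $\Lambda$.
\end{fact}

\begin{fact}[Auslander, see {\cite[Lemma 2.1]{EHIS}}]\label{aus}
For a generator-cogenerator $Z$ the following are equivalent.
\begin{enumerate}
\item[(a)] $\gldim\End Z\leq3$.
\item[(b)] Every $X$ has an exact sequence $0\to Z_1\to Z_0\to X\to0$, with $Z_i\in\add Z$, which stays exact under $\Hom(Z,-)$.
\item[(c)] Every $X$ has an exact sequence $0\to X\to Z^0\to Z^1\to0$, with $Z^i\in\add Z$, which stays exact under $\Hom(-,Z)$.
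\end{enumerate}
\end{fact}

\section{Wild classes}\label{wild}

The use of five subspaces to prove undecidability goes back to Baur \cite{Ba1}. Since our definition mentions only finite systems, we combine it with a theorem of Gurevich.

\begin{fact}[\cite{Gu}, see also \cite{GL}]\label{gur}
Consider implications $u_1=v_1\wedge\dots\wedge u_m=v_m\to u_0=v_0$ between semigroup words. Those valid in all semigroups are recursively inseparable from those that fail in some finite semigroup.
\end{fact}

\begin{theorem}\label{undec}
If $R$ is wild, then $T_R$ and the theory of finite $R$-modules are both undecidable.
\end{theorem}

\begin{proof}
Call a space with five subspaces, finite or not, \emph{standard} if $L=L_1\oplus L_2$, $L_3$ is the graph of an isomorphism $L_1\to L_2$, and $L_4,L_5$ are graphs of linear maps $L_1\to L_2$. These graphs then define two endomorphisms $a,b$ of $L_1$, and every pair of endomorphisms of a vector space arises in this way.

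Given an implication $q$ in variables $x_1,\dots,x_n$, let $q'$ result from substituting $ba^ib$ for $x_i$. We can compute a sentence $\sigma_q$ about $R$-modules $X$ which says: if $(G(X);G_1(X),\dots,G_5(X))$ is standard, then $a,b$ satisfy $q'$. If $q$ is valid in all semigroups, then $\sigma_q\in T_R$.

Suppose that $q$ fails at elements $s_1,\dots,s_n$ of a finite semigroup, acting faithfully on a finite $\F_p$-space $U$. Take copies $U_0,\dots,U_n$ of $U$. On their direct sum let $a$ send $U_i$ identically to $U_{i+1}$ and $U_n$ to zero. Let $b$ send $U_i$ to $U_0$ by $s_i$, where $s_0=1$. Then $b$ is a projection onto $U_0$ and $ba^ib=s_ib$. So $q'$ fails in the corresponding standard system $S$, and also in $S^c$. Hence $\sigma_q$ fails in a finite module. Now apply Fact \ref{gur}.
\end{proof}

We shall also need a version of Baur's argument for groups with a subgroup \cite{Ba2}.

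\begin{lemma}\label{pairs}
Let $\Lambda$ be a finite local ring with radical $J$ such that $J/J^2$ is simple and $J^{11}\neq0$. Suppose that $F'\subseteq F$ are definable functors $\md\Gamma\to\md\Lambda$, and that every pair $V'\subseteq V$ of $\Lambda$-modules is isomorphic to $F'(X)\subseteq F(X)$ for some $X\in\cC$ of length $O(\len V)$. Then $\cC$ is wild.
\end{lemma}

\begin{proof}
For a pair $V'\subseteq V$ put $G=V'/V'J$, and let $G_i$ be the image in $G$ of $\{v\in V': vJ^{i-1}\subseteq VJ^{2i}\}$.

For $1\leq k\leq6$ let $A_k=\Lambda/J^{2k}$. Since $\Lambda$ is uniserial, we may choose epimorphisms $\Lambda/J^6\to A_kJ^k\cong\Lambda/J^k$. Given a system, put $\wt L_6=0$ and let $V'$ be the image of the induced map
\[(\Lambda/J^6)\otimes\wt L\longrightarrow V=\bigoplus_{k=1}^6A_k\otimes(\wt L/\wt L_k).\]
The sixth component of this map is injective, so $G=(\Lambda/J)\otimes L$.

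Let $v\in V'$. The $k$th component of $vJ^{i-1}$ is zero if $k<i$, and lies in $VJ^{2i}$ if $k>i$. The $i$th component lies in $VJ^{2i}$ only if it is zero, and this happens exactly when $v$ has zero image in $(\Lambda/J)\otimes(L/L_i)$. Thus $G_i=(\Lambda/J)\otimes L_i$.
\end{proof}

\section{Reducing to hereditary algebras}\label{hered}

The aim of this section is the following result.

\begin{theorem}\label{dec}
If every finite $R$-module is a direct summand of a generator $Z$ satisfying \textup{(b)} of Fact \ref{aus}, then $T_R$ is decidable.
\end{theorem}

We shall translate sentences into questions of the following kind. A \emph{hereditary problem} consists of the path algebra $H$ over $\F_p$ of a finite acyclic quiver, finite $H$-modules $M_1,\dots,M_s$, integers $d_1,\dots,d_s\geq0$ and an index $r\leq s$. A \emph{solution} is an arbitrary $H$-module $V$ such that $\Ext^1(M_i,V)=0$ for all $i$ and
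\begin{equation}\label{dims}
\dim\Hom(M_i,V)=d_i\quad(i\leq r),\qquad \dim\Hom(M_i,V)\geq d_i\quad(i>r).
\end{equation}
No restriction is placed on the representation type of $H$.

We use a construction familiar from universal localization \cite{Sc}. Let $W_1,\dots,W_m$ be pairwise Hom-orthogonal bricks over $H$ and $\cW=\Filt(W_1,\dots,W_m)$. For a finite module $X$ put $X^{(0)}=X$, and choose extensions
\[0\to X^{(n)}\to X^{(n+1)}\to\textstyle\bigoplus_jW_j^{a_j}\to0\]
whose connecting maps $\Hom(W_j,W_j^{a_j})\to\Ext^1(W_j,X^{(n)})$ are bijective. The $X^{(n)}$ are finite and computable. Their union $X^\sharp$ satisfies
\[\Hom(W_j,X^\sharp)=\Hom(W_j,X),\qquad\Ext^1(\cW,X^\sharp)=0 .\]
Moreover every map $W_j\to X^\sharp/X^{(n)}$ lands in $X^{(n+1)}/X^{(n)}$, because the maps from $W_j$ to either module are classified by $\Ext^1(W_j,X^{(n)})$. By induction along a filtration,
\begin{equation}\label{trunc}
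\Hom(A,X^\sharp)=\Hom(A,X^{(l)})\qquad\text{for }A\in\cW\text{ with }\len A\leq l .
\end{equation}

\begin{proposition}\label{problem}
The hereditary problems that have a solution form a recursively enumerable set.
\end{proposition}

\begin{proof}
Let $l=\max_i\len M_i$. A \emph{certificate} consists of:
\begin{itemize}
\item pairwise Hom-orthogonal bricks $W_1,\dots,W_m$;
\item submodules $M_i'\subseteq M_i$ lying in $\cW$, with $\Hom(\cW,M_i/M_i')=0$, and with $M_i'=M_i$ for $i\leq r$;
\item finite direct sums $S_0,S_1$ of copies of the $W_j$, and a map $g:S_0^{(l)}\to S_1^{(l)}$ such that every $\Hom(M_i',g)$ is surjective.
\end{itemize}
Whenever $M_i'=M_i$, we also require the dimension of $\ker\Hom(M_i,g)$ to satisfy the $i$th condition in \eqref{dims}. These conditions can be checked effectively. So it suffices to show that a solution exists if and only if a certificate does.

\smallskip
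Suppose a certificate is given. As $\Ext^1(\cW,S_1^\sharp)=0$, the map $g$ extends step by step to $g^\sharp:S_0^\sharp\to S_1^\sharp$. Put $V^0=\ker g^\sharp$. By \eqref{trunc}, $\Hom(M_i',V^0)=\ker\Hom(M_i',g)$, and every map from $M_i'$ to the image of $g^\sharp$ lifts to $S_0^\sharp$. Hence $\Ext^1(M_i',V^0)$ embeds in $\Ext^1(M_i',S_0^\sharp)=0$.

Let $N=\bigoplus_iM_i/M_i'$. Then $\Hom(\cW,N^\sharp)=0=\Ext^1(\cW,N^\sharp)$. Let $V_0$ be the direct sum of $V^0$ and countably many copies of $N^\sharp$. Let $V_{n+1}$ be an extension of a direct sum of copies of $N^\sharp$ by $V_n$ in which all of $\Ext^1(N^\sharp,V_n)$ is killed. Since $H$ is hereditary and $N\subseteq N^\sharp$, all of $\Ext^1(N,V_n)$ is killed too. So $V=\bigcup_nV_n$ has $\Ext^1(N,V)=0$.

The functors $\Hom(A,-)$ and $\Ext^1(A,-)$, for $A\in\cW$, vanish on $V/V^0$. Therefore $\Hom(M_i',V)=\Hom(M_i',V^0)$ and $\Ext^1(M_i',V)=0$, whence $\Ext^1(M_i,V)=0$. If $M_i'\neq M_i$, then $\Hom(M_i,V)$ is infinite by the choice of $V_0$. Thus $V$ is a solution.

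\smallskip
Conversely, let $V$ be a solution. Let $\cW_V$ consist of the finite modules $A$ for which $\Hom(A,V)$ and $\Ext^1(A,V)$ are finite. The first property passes to quotients and the second to submodules. So $\cW_V$ is closed under images, and then under kernels, cokernels and extensions.

Let $M_i'$ be the largest submodule of $M_i$ with $\Hom(M_i',V)$ finite. Then $\Ext^1(M_i',V)=0$, so $M_i'\in\cW_V$. By maximality $\Hom(\cW_V,M_i/M_i')=0$, and clearly $M_i'=M_i$ for $i\leq r$. Take for $W_1,\dots,W_m$ the simple objects of $\cW_V$ occurring in the $M_i'$.

The direct limits of modules in $\cW$ form a locally finite Grothendieck category $\vec\cW$, exactly embedded in the category of arbitrary $H$-modules (see \cite{CB}). Let $V^0\in\vec\cW$ be the direct limit over all maps $A\to V$ with $A\in\cW$. Then $\Hom(A,V^0)=\Hom(A,V)$ for $A\in\cW$.

Moreover $\Ext^1(A,V^0)\to\Ext^1(A,V)$ is injective. Indeed, any class comes from an extension $0\to A'\to A''\to A\to0$ in $\cW$ and a map $A'\to V^0$. If the class dies in $V$, then $A'\to V$ extends to $A''$. This extension lifts to $V^0$, so the class is zero. Consequently $\Ext^1(M_i',V^0)=0$, and all $\Hom(W_j,V^0)$ and $\Ext^1(W_j,V^0)$ are finite.

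By Baer's criterion, an object of $\vec\cW$ on which all $\Ext^1_H(W_j,-)$ vanish is injective in $\vec\cW$. Thus, for semisimple $S\in\cW$, the module $S^\sharp$ is the injective hull of $S$ in $\vec\cW$, and its socle series is $(S^{(n)})$. Let $S_0$ be the socle of $V^0$, and embed $V^0$ in $S_0^\sharp$. The quotient is injective because $H$ is hereditary. Its socle $S_1$ is finite because the groups $\Ext^1(W_j,V^0)$ are. We obtain an exact sequence $0\to V^0\to S_0^\sharp\to S_1^\sharp\to0$. The last map restricts to $g:S_0^{(l)}\to S_1^{(l)}$, and by \eqref{trunc} this completes a certificate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dec}]
\

\noindent\textbf{Step 1.}
Since $T_R$ is recursively enumerable, it is enough to enumerate the sentences that hold in some arbitrary module. By the Baur--Monk theorem, a sentence is equivalent to a disjunction of conjunctions of conditions $|F(X)|=n$ and $|F(X)|\geq n$, with $F$ definable. Such an equivalence can be found by searching for a proof. Each $F$ can be replaced by its finitely many layers $p^jF/p^{j+1}F$. So it suffices to enumerate the satisfiable conjunctions $\sigma$ of the form
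\[\dim F_i(X)=d_i\quad(i\leq r),\qquad\dim F_i(X)\geq d_i\quad(r<i\leq s),\]
where $pF_i=0$.

\step{Step 2.}
Let $Z$ be any finite generator such that $\add Z$ contains the modules attached to $F_1,\dots,F_s$ in Fact \ref{functors}. Then each $F_i$ is exact on every short exact sequence that stays exact under $\Hom(Z,-)$. Let $F_{s+1}(X)$ and $F_{s+2}(X)$ be the subgroups killed by $p$ in $X$ and in $\Ext^1(Z,X)$, respectively.

Consider maps $f:Y_1\to Y_0$ between arbitrary direct sums of copies of the indecomposable summands $Z_a$ of $Z$. Call $f$ a \emph{witness} if $F_i(f)$ is injective for all $i\leq s+2$, and the dimensions of the spaces $\coker F_i(f)$, $i\leq s$, are as prescribed by $\sigma$.

If $f$ is a witness, then $f$ and $\Ext^1(Z,f)$ are injective. So
\[0\to Y_1\to Y_0\to\coker f\to0\]
stays exact under $\Hom(Z,-)$, and $\coker f$ satisfies $\sigma$.

Conversely, let an arbitrary module $X$ satisfy $\sigma$, and use the hypothesis to choose $Z$ as above with property (b). Write $X$ as a direct limit of finite modules. Then $\Hom(Z,X)$ has flat dimension at most $1$ over $\End Z$. This ring is finite, so the projective dimension is at most $1$ as well. A projective resolution comes from an exact sequence $0\to Y_1\to Y_0\to X\to0$ which stays exact under $\Hom(Z,-)$, and its first map is a witness. Thus $\sigma$ is satisfiable if and only if it has a witness for some $Z$.

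\step{Step 3.}
Fix $Z$. Form the quiver with vertices $a^-,a^+$ for each $Z_a$, and an arrow $\beta:a^-\to b^+$ for each $\beta\in\Hom(Z_a,Z_b)$. Given an arbitrary representation $V$ over $\F_p$, choose bases and lift each $V_\beta$ to a column-finite integer matrix $\wt V_\beta$. This gives a map $f=\sum_\beta\beta\otimes\wt V_\beta$ as in Step 2, and every such map arises in this way. Since $pF_i=0$,
\[F_i(f)=\sum_\beta F_i(\beta)\otimes V_\beta:\ \bigoplus_aF_i(Z_a)\otimes V_{a^-}\longrightarrow\bigoplus_bF_i(Z_b)\otimes V_{b^+}.\]

Let $H$ be the path algebra whose modules are the representations of the opposite quiver. The dual of $F_i(f)$ is $\Hom_H(\rho_i,V^*)$ for a computable map $\rho_i$ between finite projective $H$-modules. Likewise, for an arbitrary $H$-module $V'$, the dual of $\Hom_H(\rho_i,V')$ is the map $F_i(f)$ belonging to $V'^*$. So a witness exists if and only if, for some $V'$, all the maps $\Hom_H(\rho_i,V')$ are surjective and their kernels have the prescribed dimensions.

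As $H$ is hereditary, $\Hom_H(\rho_i,V')$ is surjective exactly when
\[\Hom(\ker\rho_i,V')=0=\Ext^1(\coker\rho_i,V').\]
Here $\ker\rho_i$ is projective, and the kernel of $\Hom_H(\rho_i,V')$ is $\Hom(\coker\rho_i,V')$. We have therefore computed a hereditary problem from $(\sigma,Z)$. Searching through all $Z$ and using Proposition \ref{problem} enumerates the satisfiable $\sigma$.
\end{proof}

\section{Preparatory lemmas}\label{prep}

In the first three results $\Lambda$ is a finite ring with radical $J$, and $\cF$ is a class of $\Lambda$-modules which is closed under submodules and finite direct sums and is \emph{not wild}.

\begin{lemma}\label{thin}
Let $I$ be an ideal of $\Lambda$, and put $tX=\{x\in X:xI=0\}$. Then $\len(Y\cap XI)$ is bounded as $X$ ranges over $\cF$ and $Y$ over the indecomposable direct summands of $tX$.
\end{lemma}

\begin{proof}
Put $\beta=|\Lambda|^{|I|}$, and suppose that $m=\len(Y\cap XI)>5\beta^{10}+4$. We show that $\cF$ is wild. Let $E=\End Y$, $K=E/\rad E$, and let $\pi:tX\to Y$ be a retraction.

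The group $Y$ has a chain of subgroups, stable under $\rad E$, with factors of order $p$. The subgroup $Y\cap XI$ meets $m$ of the differences of consecutive terms. So it contains elements $y_1,\dots,y_m$ in distinct orbits of $1+\rad E$. Fix also $0\neq y_0\in Y\cap XI$. An automorphism of $Y$ fixing $y_0$ lies in $1+\rad E$. Hence the pairs $(y_0,y_j)$, $j\geq1$, lie in distinct orbits of the automorphism group of $Y$.

Each $y_j$ has the form $\sum_{r\in I}x_rr$. So there is a submodule $X_j\subseteq X$ with $|X_j|\leq\beta$ and $y_j\in X_jI$. For a four-element set $A\subseteq\{1,\dots,m\}$ put
\[Y_A=\pi\Big(tX\cap\big(X_0+\textstyle\sum_{j\in A}X_j\big)\Big).\]
Say that $A$ \emph{blocks} $i$ if some automorphism of $Y$ sends both $y_0$ and $y_i$ into $Y_A$. Since $|Y_A|\leq\beta^5$, the set $A$ blocks at most $\beta^{10}$ indices. As $m-4>5\beta^{10}$, a count of ordered five-tuples gives five distinct indices none of which is blocked by the other four. Renumber them $1,\dots,5$.

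Replace $X$ by $Y+X_0+\dots+X_5$. Now $tX=Y\oplus Y'$ with $|Y'|\leq\beta^6<|Y|$, so $Y'$ has no direct summand isomorphic to $Y$.

For any module $X'$ put $G(X')=\Hom(Y,tX')/\rad(Y,tX')$. Let $G_i(X')$ be the $K$-span of the classes of those $h$ for which $h(y_0),h(y_i)\in X'I$. These are definable functors. Given a system $S$, put $\wt L_0=\wt L$ and
\[X_S=tX\otimes\wt L+\sum_{j=0}^5X_j\otimes\wt L_j\subseteq X\otimes\wt L .\]
Then $X_S\in\cF$, $tX_S=tX\otimes\wt L$ and $X_SI=\sum_jX_jI\otimes\wt L_j$. Hence $G(X_S)=K\otimes L$. The maps $y\mapsto y\otimes w$, $w\in\wt L_i$, show that $G_i(X_S)\supseteq K\otimes L_i$.

Conversely, suppose $h(y_0),h(y_i)\in X_SI$, and let $\lambda:\wt L\to\Z$ vanish on $\wt L_i$. The endomorphism $\pi(1\otimes\lambda)h$ of $Y$ sends $y_0$ and $y_i$ into $Y_A$, where $A=\{1,\dots,5\}\setminus\{i\}$. So it lies in $\rad E$. This holds for every such $\lambda$, so the class of $h$ lies in $K\otimes L_i$. Thus $X_S$ realizes $S^{[K:\F_p]}$.
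\end{proof}

\begin{lemma}\label{radicals}
Up to isomorphism, only finitely many indecomposable modules are direct summands of modules $XJ$ with $X\in\cF$.
\end{lemma}

\begin{proof}
We prove the following by induction on $l$. For every $b$ there is a bound on the length of the indecomposable modules $Y$ with $YJ^l=0$ for which there are $X\in\cF$ and $Y'$ with
\[XJ\subseteq Y\oplus Y'\subseteq X,\qquad\len Y/(Y\cap XJ)\leq b .\]
The lemma is the case $b=0$, with $l$ large. The case $l=0$ is trivial, so let $l\geq1$. Below, bounds may depend on $\cF$, $l$ and $b$.

Put $I=J^l$ and $M=Y\oplus Y'$. Since $X/M$ is semisimple, we can choose $X'\supseteq M$ such that $X'/M$ is a complement of $(M+tX)/M$. Then $X=X'+tX$, so $X'I=XI$. Also $tX'=tM=Y\oplus tY'$. By Lemma \ref{thin}, $Y\cap XI$ has bounded length. It contains $(Y\cap XJ)J^{l-1}$, so $YJ^{l-1}$ has bounded length too. Therefore
\[Y_1=\{y\in Y:yJ^{l-1}=0\}\]
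has bounded index in $Y$.

The submodule $X_1=\{x\in X:xJ\subseteq Y_1\oplus Y'\}$ has bounded index in $X$, because $X/X_1$ embeds in $\Hom_\Z(J,Y/Y_1)$. So $X_1J$ has bounded index in $XJ$, and $Y_1\cap X_1J$ has bounded index in $Y_1$. Since $X_1J\subseteq Y_1\oplus Y'\subseteq X_1$, induction bounds the lengths of the indecomposable summands of $Y_1$.

There are now finitely many possibilities for $Y/Y_1$ and for each such summand $A$. Suppose that $A$ occurs in $Y_1$ more than $|\Ext^1(Y/Y_1,A)|$ times. Then two components of the class of $0\to Y_1\to Y\to Y/Y_1\to0$ coincide. Subtracting one from the other splits a copy of $A$ off $Y$, which is impossible. So $\len Y$ is bounded.
\end{proof}

\begin{proposition}\label{generator}
Suppose in addition that $\cF$ is a torsion-free class containing $\Lambda$. Then there is $B\in\cF$, with $\Lambda\in\add B$, such that every $X\in\cF$ has an exact sequence $0\to B_1\to B_0\to X\to0$, with $B_i\in\add B$, which stays exact under $\Hom(B,-)$.
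\end{proposition}

\begin{proof}
Write $\tp X=X/XJ$, and let $Q$ be the direct sum of the modules in Lemma \ref{radicals}. Let $\delta:0\to X'\to X\to X''\to0$ be exact. If $\tp$ is exact on $\delta$, then $0\to X'J\to XJ\to X''J\to0$ is exact. Call $\delta$ \emph{layered} if $\tp$ is exact on $\delta$ and this last sequence splits. We describe layered sequences in two ways.

First, $\delta$ is layered if and only if its class lies in the image of
\[\Ext^1(\tp X'',X'J)\to\Ext^1(X'',X').\]
Indeed, the class lies in the image if and only if there is a submodule $A\subseteq X$, mapping isomorphically onto $X''J$, such that $X/(X'J\oplus A)$ is semisimple. This quotient has length $\len\tp X'+\len\tp X''$, which is at least $\len\tp X$. So the condition says precisely that $XJ=X'J\oplus A$ and that $\tp$ is exact on $\delta$.

Second, for a definable functor $F$ put
\[d_F(\delta)=\len F(X')-\len F(X)+\len F(X''),\]
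and write $d_M$ for $d_{\Hom(M,-)}$. Thus $d_M\geq0$, with equality exactly when $\Hom(M,-)$ is exact on $\delta$. By Fact \ref{functors}, $d_F=\sum_Mc_Md_M$ is a finite sum over indecomposable non-projective modules $M$. On the almost split sequence $\alpha_M$ ending in $M$, only $d_M$ is nonzero. So $c_M$ has the sign of $d_F(\alpha_M)$.

The functor $\tp$ is right exact, so all its coefficients are non-negative. Hence it is exact on $\delta$ if and only if $d_M(\delta)=0$ for all $M$ in a certain finite set $\mathcal B$. On such sequences the functor $F(X)=\Hom(Q,XJ)$ is left exact. These sequences include $\alpha_M$ for $M\notin\mathcal B$, so the coefficients of $F$ outside $\mathcal B$ are non-negative. It follows that there is a module $B'$ such that $\Hom(B',-)$ is exact on $\delta$ if and only if both $\tp$ and $F$ are. If the terms of $\delta$ lie in $\cF$, then $X''J\in\add Q$, and the latter condition means that $\delta$ is layered. Let $B$ be the direct sum of $\Lambda$ and the largest quotient of $B'$ in $\cF$. Then a short exact sequence in $\cF$ is layered if and only if it stays exact under $\Hom(B,-)$.

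For $X\in\cF$, take right $\add B$-approximations, giving layered sequences
\[0\to X'\to B_0\to X\to0,\qquad\delta:\ 0\to X''\to B_1\to X'\to0 .\]
The class of $\delta$ comes from $\Ext^1(\tp X',X''J)$, and $\tp X'\to\tp B_0$ is a split monomorphism. So $\delta$ is the restriction of a layered extension of $B_0$ by $X''$. That extension lies in $\cF$, so it stays exact under $\Hom(B,-)$ and splits. Hence $\delta$ splits and $X'\in\add B$.
\end{proof}

Let $\cN$ be a torsion class. Call $M\in\cN$ \emph{good in $\cN$} if every $X\in\cN$ has a left $\add M$-approximation with cokernel in $\add M$. This does not depend on the approximation chosen.

\begin{lemma}\label{switch}
Let $M\in\cN$. If every $X\in\cN$ has a right $\add M$-approximation with kernel in $\add M$, then $M$ is good in $\cN$.
\end{lemma}

\begin{proof}
Let $u:X\to M^0$ be a left approximation with cokernel $c:M^0\to Y$. Let $g:M_0\to Y$ be a right approximation with kernel $M_1\in\add M$. Write $c=gv$. Then $vu$ lands in $M_1$, so $vu=wu$ for some $w:M^0\to M_1$. Hence $v-w=sc$ for some $s:Y\to M_0$. Now $gsc=c$, so $gs=1$ and $Y\in\add M$.
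\end{proof}

A \emph{good cogenerator} is a cogenerator $Z$ that is good in $\md R$. For such $Z$, call a short exact sequence \emph{$Z$-exact} if it stays exact under $\Hom(-,Z)$. Let $E_Z(X,Y)\subseteq\Ext^1(X,Y)$ be the group of classes of $Z$-exact sequences. It consists of the classes killed by every map $Y\to Z$, and it is the relative Ext group of \cite{ASo}. Every module has a $Z$-exact coresolution by $\add Z$ of length one. So a $Z$-exact sequence induces, in either variable, a six-term exact sequence for $\Hom$ and $E_Z$ which ends in zero.

Put $\Gamma=\End Z$ and
\[\Phi=\Phi_Z=E_Z(Z,-):\md R\to\md\Gamma ,\]
and let $\cN$ be the essential image of $\Phi$.

\begin{lemma}\label{stage}
Let $Z$ be a good cogenerator.
\begin{enumerate}
\item[(i)] $\Phi$ is definable and full, and it kills exactly the maps that factor through $\add Z$. The class $\cN$ is a torsion class and is covered by $\md R$.
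\item[(ii)] If $\Phi M$ is good in $\cN$, then $Z\oplus M$ is a good cogenerator.
\item[(iii)] $\Phi X$ has a projective presentation $P_1\to P_0$ such that the cokernel of $\Hom(P_0,\Phi Y)\to\Hom(P_1,\Phi Y)$ is $E_Z(X,Y)$, naturally in $Y$. It can be chosen minimal if $X$ has no nonzero summand in $\add Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The functor $\Phi$ is the intersection of the kernels of the natural maps $\Ext^1(Z,X)\to D\Hom(X,Z)$, $\xi\mapsto(u\mapsto\chi(u_*\xi))$, where $\chi\in D\Ext^1(Z,Z)$. So it is definable.

A $Z$-exact coresolution $0\to X\to Z^0\xrightarrow{f}Z^1\to0$ gives a projective presentation $\Hom(Z,f)$ of $\Phi X$. Lifting maps to these presentations shows that $\Phi$ is full. If $\Phi(u)=0$, the lift of $u$ is null-homotopic in the last term, and then $u$ factors through $Z^0$. Conversely $\Phi Z=0$.

Any $\Gamma$-module $N$ is presented by $\Hom(Z,f)$ for some $f$ in $\add Z$. The map $f$ is the end of a $Z$-exact sequence if and only if $f$ is surjective and $\Ext^1(f,Z)$ is injective. These conditions say that
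\[N\otimes_\Gamma Z=0\quad\text{and}\quad N\otimes_\Gamma D\Ext^1(Z,Z)=0 .\]
They define a torsion class, which is therefore $\cN$. For $N\in\cN$ we have $N\cong\Phi(\ker f)$, and $f$ may be chosen so that $\len\ker f=O(\len N)$.

(ii) Lift a left $\add\Phi M$-approximation of $\Phi X$ to a map $X\to M^n$. By (i), the map $X\to Z^0\oplus M^n$ is a left $\add(Z\oplus M)$-approximation. It begins a $Z$-exact sequence, with last term $Y$ say. Since $\Phi$ is right exact on this sequence, $\Phi Y\in\add\Phi M$. So $Y\in\add(Z\oplus M)$ by (i).

(iii) Use the presentation $\Hom(Z,f)$. The map in question is $E_Z(Z^1,Y)\to E_Z(Z^0,Y)$, whose cokernel is $E_Z(X,Y)$. We may assume that $f$ has no isomorphism as a direct summand. It has a summand $Z'\to0$ only if $Z'$ is a summand of $X$. This gives the last assertion.
\end{proof}

An \emph{enlargement} of $Z$ is a good cogenerator $Z'$ with $Z\in\add Z'$.

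\begin{proposition}\label{enlarge}
Suppose that $R$ is not wild. Then a good cogenerator exists, and every good cogenerator $Z$ has the following properties.
\begin{enumerate}
\item[(i)] There is an enlargement $Z'$ such that $\Phi=\Phi_Z$ is exact on $Z'$-exact sequences. The induced maps $E_{Z'}(X,Y)\to\Ext^1_\Gamma(\Phi X,\Phi Y)$ are injective.
\item[(ii)] If $C\in\cN$ is $\tau$-rigid, there is $M\in\Fac C$ with $C\in\add M$ such that every $X\in\Fac C$ has a surjective right $\add M$-approximation with kernel in $\add M$. This $M$ is good in $\cN$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cN$ be any torsion class in $\md\Gamma$ which is not wild, and put $\overline\Gamma=\Gamma/\ann\cN$. Then $D\cN$ is a torsion-free class of left $\overline\Gamma$-modules containing $\overline\Gamma$, and it is not wild. Dualizing Proposition \ref{generator} gives a module $\overline M$, good in $\cN$, which cogenerates every module in $\cN$. For $\cN=\md R$ this is a good cogenerator.

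(i) By Lemma \ref{stage}, the class $\cN$ belonging to $Z$ is not wild, and we can take $Z'=Z\oplus M$ with $\Phi M=\overline M$. Let $0\to Y\to X'\to X\to0$ be $Z'$-exact. Every map $\Phi Y\to\overline M$ factors through $\Phi X'$, so $\Phi Y\to\Phi X'$ is injective. If it splits, then $1_Y$ is the sum of a map that extends to $X'$ and a map that factors through $\add Z$. The second map also extends to $X'$, so the original sequence splits.

(ii) The torsion-free class in Fact \ref{tilt} is covered by $\Fac C\subseteq\cN$, so it is not wild. Apply Proposition \ref{generator} to it and put $M=B\otimes_\Lambda U$. For $X\in\cN$, every map $M\to X$ lands in the trace of $C$ in $X$, which belongs to $\Fac C$. So Lemma \ref{switch} applies.
\end{proof}

\section{The main theorem}\label{mainsec}

\begin{theorem}\label{main}
For a finite ring $R$ the following are equivalent.
\begin{enumerate}
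\item $T_R$ is decidable.
\item $R$ is not wild.
\item Every finite $R$-module is a direct summand of a finite generator-cogenerator $Z$ with $\gldim\End_R(Z)\leq3$.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem \ref{undec} shows that (1) implies (2). Theorem \ref{dec} and Fact \ref{aus} show that (3) implies (1). Assume (2).

For a good cogenerator $Z$ and a module $T$, call the pair $(Z,T)$ \emph{bad} if no enlargement $Z'$ of $Z$ has $T\in\add Z'$. A good cogenerator exists, so by Fact \ref{aus} it suffices to show that there are no bad pairs. If $(Z,T)$ is bad, so is $(Z',T)$ for every enlargement $Z'$. By Proposition \ref{enlarge}(ii) and Lemma \ref{stage}(ii), $\Phi_ZT$ is not $\tau$-rigid when $(Z,T)$ is bad. In particular $E_Z(T,T)\neq0$, by Lemma \ref{stage}(iii) and Fact \ref{AR}.

Suppose that bad pairs exist, and choose one for which $N=\Phi_ZT$ has an endomorphism ring of least order.

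\step{Reduction to a brick.}
Suppose that $u\in\End N$ is nonzero and not invertible. Its image lies in $\cN$, so it is $\Phi\wt M$ for some $\wt M$. The group $\End(\Phi\wt M)$ embeds in the set of non-units of $\End N$. So $(Z,\wt M)$ is not bad, and $\wt M\in\add Z'$ for some enlargement $Z'$. But then $(Z',T)$ is bad and $\End(\Phi_{Z'}T)$ is a proper quotient of $\End N$, a contradiction. Hence $K=\End N$ is a field.

Enlarging $Z$ does not change $K$. We may therefore assume that
\begin{equation}\label{sat}
E_{Z'}(T,T)=E_Z(T,T)\quad\text{for every enlargement $Z'$ of $Z$.}
\end{equation}
Discarding summands in $\add Z$, we may also assume that $T$ is indecomposable. Choose $Z'$ as in Proposition \ref{enlarge}(i), and write $E=E_Z$, $E'=E_{Z'}$. Put $e=\dim_KE(T,T)$, so that $e\geq1$.

\step{The self-extensions of $N$.}
Let $T_1=T$. Suppose that $T_n$ has been defined and that $E'(T_n,T)=E(T_n,T)$ has dimension $e^n$ over $K$. A basis gives a $Z'$-exact sequence
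\[0\to T^{e^n}\to T_{n+1}\to T_n\to0\]
whose connecting map $\Hom(T^{e^n},T)\to E(T_n,T)$ is onto. The six-term sequences show that $E(T_{n+1},T)$ and $E'(T_{n+1},T)$ both have dimension $e^{n+1}$, so the construction continues.

Put $N_n=\Phi T_n$. Proposition \ref{enlarge}(i), Lemma \ref{stage}(iii) and Fact \ref{AR} give
\begin{equation}\label{equal}
|E'(T_n,T)|\leq|\Ext^1_\Gamma(N_n,N)|\leq|E(T_n,T)|,
\end{equation}
and equality holds throughout. Thus $0\to N^{e^n}\to N_{n+1}\to N_n\to0$ is exact, and its components form a basis of $\Ext^1_\Gamma(N_n,N)$.

This is the usual construction of projective covers in the length category $\Filt(N)$. It shows that $N_n$ is a projective generator of the subcategory $\Filt_n(N)$ of objects of Loewy length at most $n$, with radical layers $N,N^e,\dots,N^{e^{n-1}}$. So $\Lambda_n=\End N_n$ is local, and $\Hom(N_n,-)$ is an equivalence from $\Filt_n(N)\subseteq\cN$ to $\md\Lambda_n$. In particular $\Lambda_n$ is not wild.

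\step{Case 1: $e\geq2$.}
Let $\Lambda=\Lambda_3$, with radical $J$. Then $J$ is generated by $e$ elements and has composition length $e+e^2$. So it is free of rank $e$ over $\Lambda/J^2$. Every $\Lambda/J^2$-module is therefore of the form $J^{\oplus m}/A=(\Lambda^m/A)J$. By Lemma \ref{radicals}, $\Lambda/J^2$ has finite representation type. But its separated diagram is an edge with valuation $(e,e)$, which is not Dynkin. This contradicts \cite[Theorem X.2.6]{ARS}.

\medskip
From now on $e=1$. By Lemma \ref{stage}(iii) and Fact \ref{AR}, $\Hom(N,\tau N)$ has order $|K|$. Fix $0\neq\varphi:N\to\tau N$. It generates $\Hom(N,\tau N)$ over $K$. It also generates it over $\End(\tau N)$, which is local with residue field isomorphic to $K$.

\step{Case 2: $e=1$ and $\varphi$ is injective.}
We construct a $\tau$-rigid module from $N$, in the spirit of the twists used in \cite{PY}. Let $x_1,\dots,x_m$ be a $K$-basis of $N$, let $x=(x_1,\dots,x_m)\in N^m$, and put $C=N^m/x\Gamma$. Linear independence gives $\Hom(C,N)=0$ and, since $\varphi$ is injective, $\Hom(C,\tau N)=0$. Hence
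\begin{equation}\label{orth}
\Hom(\Fac C,N)=0,\qquad\Ext^1(N,\Fac C)=0 .
\end{equation}
Every element of a module $Y\in\Fac N$ is the image of $x$ under some map $N^m\to Y$. So $\Ext^1(C,Y)$ embeds in $\Ext^1(N^m,Y)$. By \eqref{orth} and Fact \ref{tilt}, $C$ is $\tau$-rigid. Let $M$ be given by Proposition \ref{enlarge}(ii) for $C$.

We claim that every $X\in\Fac N$ has the form $N^a\oplus X'$ with $X'\in\Fac C$. As $N$ is a brick, every nonzero map $X\to N$ splits. So we may assume $\Hom(X,N)=0$. Take an epimorphism $\pi:N^r\to X$. Let $N'$ be the sum of the images of the maps $u:N^m\to N^r$ with $\pi u(x)=0$. Then $N'$ is a direct summand of $N^r$ and contains $\ker\pi$. So $N^r/N'\in\add N$ is a quotient of $X$, and must vanish. Each $\pi u$ factors through $C$, which proves the claim.

For $X\in\cN$, write the trace of $N$ in $X$ as $N^a\oplus X'$ in this way. Take a surjective right $\add M$-approximation $M_0\to X'$ with kernel $M_1\in\add M$. By \eqref{orth}, the map $N^a\oplus M_0\to X$ is a right $\add(N\oplus M)$-approximation, and its kernel is $M_1$. So $N\oplus M$ is good in $\cN$ by Lemma \ref{switch}. By Lemma \ref{stage}(ii), $(Z,T)$ is not bad, a contradiction.

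\step{Case 3: $e=1$ and $N_0=\ker\varphi\neq0$.}
Let $M=N/N_0\subseteq\tau N$, and write $M=\Phi\wt M$. The groups $\Hom(N,M)$ and $\Hom(M,\tau N)$ both have order $|K|$. So $\theta_N(M)=0=\theta_N(N)$, and hence $\theta_N(N_0)=0$. Since $N$ is a brick, $\Hom(N,N_0)=0$, and therefore $\Hom(N_0,\tau N)=0$. We conclude that
\begin{equation}\label{vanish}
\Hom(N,N_0)=\Ext^1(N,N_0)=\Hom(N_0,M)=\Hom(M,N)=0 .
\end{equation}

Lift $N\to M$ to a map $T\to\wt M$. The induced map $E(T,T)\to E(T,\wt M)$ is dual to $\Hom(M,\tau N)\to\Hom(N,\tau N)$, so it is nonzero. An enlargement of $Z$ having $\wt M$ as a summand would therefore violate \eqref{sat}. Thus $(Z,\wt M)$ is bad. So is $(Z',\wt M)$, and $E'(\wt M,\wt M)\neq0$.

Starting from $\wt M_1=\wt M$, we can now choose non-split $Z'$-exact sequences
\[0\to\wt M\to\wt M_{n+1}\to\wt M_n\to0,\]
because $E'(\wt M_n,\wt M)$ maps onto $E'(\wt M,\wt M)$ by restriction. By Proposition \ref{enlarge}(i), applying $\Phi$ gives non-split exact sequences
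\[\eta_n:\ 0\to M\to M_{n+1}\to M_n\to0 .\]

We claim that there are exact sequences $0\to Q_n\to N_n\to M_n\to0$ with $Q_n$ filtered by copies of $N_0$. This is clear for $n=1$. Given the claim for $n$, we have $\Hom(Q_n,M)=0$. So $\eta_n$ pulls back to a nonzero class in $\Ext^1(N_n,M)$. By \eqref{equal}, $\Ext^1(N_n,N)$ is the whole of the cokernel in Fact \ref{AR}, for the presentation in Lemma \ref{stage}(iii). That cokernel is right exact in its second argument. So $\Ext^1(N_n,N)\to\Ext^1(N_n,M)$ is onto. Lift our class to a nonzero element of the one-dimensional space $\Ext^1(N_n,N)$. The middle term of this extension is $N_{n+1}$. It maps onto $M_{n+1}$, and the kernel is an extension of $Q_n$ by $N_0$. This proves the claim.

Take $n=12$. The ring $\Lambda_n$ is uniserial of composition length $n$, so every $V\in\Filt_n(N)$ is a direct sum of modules $N_j$ with $1\leq j\leq n$. Let $V^0\subseteq V$ be the corresponding sum of the $Q_j$. By \eqref{vanish}, every map $V\to V'$ in $\Filt_n(N)$ sends $V^0$ into $V'^0$. We may thus define functors $\md\Gamma\to\md\Lambda_n$ by
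\[F(X)=\Hom(N_n,X),\qquad F'(X)=\{h\in F(X):h(Q_n)=0\}.\]

Given $V'\subseteq V$ in $\Filt_n(N)$, put $X=V/V'^0\in\cN$. By \eqref{vanish}, $\Hom(N_n,V)\to F(X)$ is bijective. A map $h:N_n\to V$ corresponds to an element of $F'(X)$ if and only if $h(Q_n)\subseteq V'^0$. This holds if $h$ lands in $V'$. Conversely, if it holds, the composite $N_n\to V/V'$ factors through $M_n$, and so is zero by \eqref{vanish}. Thus the pair $F'(X)\subseteq F(X)$ is isomorphic to
\[\Hom(N_n,V')\subseteq\Hom(N_n,V),\]
and every pair of $\Lambda_n$-modules occurs. By Lemma \ref{pairs}, $\cN$ is wild. So $R$ is wild, which is the final contradiction.
\end{proof}

We now compare wildness in our sense with the classical notion.

\begin{theorem}\label{prest}
Let $R$ be a finite-dimensional algebra over a finite field $F$. Then $T_R$ is decidable if and only if $R\otimes_F\overline F$ is tame.
\end{theorem}

\begin{proof}
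Put $k=\overline F$ and $\overline R=R\otimes_{\F_p}k$. This algebra is a product of Galois twists of $R\otimes_Fk$, so it is tame exactly when $R\otimes_Fk$ is.

Suppose $T_R$ is undecidable, so that $R$ is wild. Send $X$ to the representation of the five-subspace quiver with maps $G_i(X)\oplus G(X)\to G(X)$, given by the inclusion and by zero. Every finite representation over $\F_p$ is a direct summand of one of these. The same pp-formulae define an interpretation functor from arbitrary $\overline R$-modules to representations over $k$, and this functor commutes with extension of scalars. Every finite-dimensional representation over $k$ is a summand of one extended from $\F_p$. So the image generates all representations as a definable category. Such interpretation functors preserve tameness \cite[\S5]{GP}, and the five-subspace quiver is not tame. Hence $\overline R$ is not tame.

Conversely, suppose that $\overline R$ is not tame. For the rest of the proof, modules over $k$-algebras are finite-dimensional. We transfer a lower bound from another algebra, as in \cite{Op}. Let $A$ be the exterior algebra of $k^3$. By \cite{Dr} there is a finite-dimensional bimodule $B$ such that $\Psi=-\otimes_AB$, from $A$-modules to $\overline R$-modules, is exact and reflects isomorphism classes. Let $\Psi'=\Hom_{\overline R}(B,-)$ be its right adjoint.

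Every non-injective indecomposable $A$-module $Y$ is a summand of $\Psi'\Psi Y$, as observed by Nagase (see \cite[\S1]{GP}). Indeed, otherwise the unit factors through the almost split sequence starting at $Y$. Then $\Psi$ splits that sequence, and so fails to reflect isomorphism classes.

Every $\overline R$-module is a summand of $X\otimes k$ for a finite $R$-module $X$. If $T_R$ were decidable, we could choose $Z$ as in Theorem \ref{main}(3) with $B\in\add(Z\otimes k)$. Extend scalars in Fact \ref{aus}(b) and apply $\Psi'$. This shows that every $Y$ as above is a summand of the cokernel of a monomorphism in $\add\Psi'(Z\otimes k)$. So the stable category of $A$ has dimension at most $1$. But this dimension is $2$, by Rouquier's theorem \cite[Theorem 4.1]{Ro}.
\end{proof}

When $R$ contains no field, the following test can be used instead.

\begin{corollary}\label{count}
If a finite ring $R$ has $2^{o(n^2)}$ isomorphism classes of modules of length $n$, then $T_R$ is decidable.
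\end{corollary}

\begin{proof}
There are at least $p^{5n^2}$ ways to choose five subspaces of dimension $n$ in $\F_p^{2n}$. So there are at least $p^{n^2}$ isomorphism classes of systems of dimension $2n$. By the Krull--Schmidt theorem, their $c$th powers are pairwise non-isomorphic. Hence a wild ring has at least $p^{n^2}$ modules of length $O(n)$. Now apply Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{CCWX}

\bibitem[ARS]{ARS} M. Auslander, I. Reiten, S. O. Smal\o, \emph{Representation Theory of Artin Algebras}, Cambridge University Press, 1995.

\bibitem[AS]{AS} M. Auslander, S. O. Smal\o, Almost split sequences in subcategories, J. Algebra 69 (1981), 426--454.

\bibitem[ASo]{ASo} M. Auslander, \O. Solberg, Relative homology and representation theory I, Comm. Algebra 21 (1993), 2995--3031.

\bibitem[Ba1]{Ba1} W. Baur, Decidability and undecidability of theories of abelian groups with predicates for subgroups, Compositio Math. 31 (1975), 23--30.

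\bibitem[Ba2]{Ba2} W. Baur, Undecidability of the theory of abelian groups with a subgroup, Proc. Amer. Math. Soc. 55 (1976), 125--128.

\bibitem[CCWX]{CCWX} L. Chen, Z. Chen, Y. Wen, W. Xia, Auslander--Reiten translation and the representation dimension of tame algebras, arXiv:2611.41684.

\bibitem[CB]{CB} W. Crawley-Boevey, Locally finitely presented additive categories, Comm. Algebra 22 (1994), 1641--1674.

\bibitem[Dr]{Dr} Yu. A. Drozd, Tame and wild matrix problems, in: Representation Theory II, Lecture Notes in Math. 832, Springer, 1980, 242--258.

\bibitem[EHIS]{EHIS} K. Erdmann, T. Holm, O. Iyama, J. Schr\"oer, Radical embeddings and representation dimension, Adv. Math. 185 (2004), 159--177.

\bibitem[G1]{G1} L. Gregory, Decidability of theories of modules over tubular algebras, Proc. London Math. Soc. 123 (2021), 460--497.

\bibitem[G2]{G2} L. Gregory, Decidability for the theory of modules over a Pr\"ufer domain, arXiv:2107.05152.

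\bibitem[GLPT]{GLPT} L. Gregory, S. L'Innocente, G. Puninski, C. Toffalori, Decidability of the theory of modules over Pr\"ufer domains with infinite residue fields, arXiv:1706.08940.

\bibitem[GLT]{GLT} L. Gregory, S. L'Innocente, C. Toffalori, Decidability of the theory of modules over Pr\"ufer domains with dense value groups, arXiv:1906.03902.

\bibitem[GP]{GP} L. Gregory, M. Prest, Representation embeddings, interpretation functors and controlled wild algebras, J. London Math. Soc. 94 (2016), 747--766.

\bibitem[Gu]{Gu} Yu. Gurevich, The word problem for certain classes of semigroups, Algebra i Logika 5 (1966), no. 5, 25--35.

\bibitem[GL]{GL} Yu. Gurevich, H. R. Lewis, The word problem for cancellation semigroups with zero, J. Symbolic Logic 49 (1984), 184--191.

\bibitem[HR]{HR} D. Happel, C. M. Ringel, Tilted algebras, Trans. Amer. Math. Soc. 274 (1982), 399--443.

\bibitem[Iy]{Iy} O. Iyama, Rejective subcategories of artin algebras and orders, arXiv:math/0311281.

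\bibitem[MV]{MV} R. McKenzie, M. Valeriote, \emph{The Structure of Decidable Locally Finite Varieties}, Birkh\"auser, 1989.

\bibitem[Op]{Op} S. Oppermann, Wild algebras have one-point extensions of representation dimension at least four, J. Pure Appl. Algebra 213 (2009), 1945--1960.

\bibitem[PY]{PY} P.-G. Plamondon, T. Yurikusa, Tame algebras have dense $\mathbf g$-vector fans, Int. Math. Res. Not. (2023), 2701--2747.

\bibitem[Pr1]{Pr88} M. Prest, \emph{Model Theory and Modules}, Cambridge University Press, 1988.

\bibitem[Pr2]{Pr09} M. Prest, \emph{Purity, Spectra and Localisation}, Cambridge University Press, 2009.

\bibitem[PT]{PT} G. Puninski, C. Toffalori, Towards the decidability of the theory of modules over finite commutative rings, Ann. Pure Appl. Logic 159 (2009), 49--70.

\bibitem[Ri]{Ri} C. M. Ringel, Representations of $K$-species and bimodules, J. Algebra 41 (1976), 269--302.

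\bibitem[Ro]{Ro} R. Rouquier, Representation dimension of exterior algebras, Invent. Math. 165 (2006), 357--367.

\bibitem[Sc]{Sc} A. Schofield, Universal localisations of hereditary rings, arXiv:0708.0257.

\bibitem[Sm]{Sm} S. O. Smal\o, Torsion theories and tilting modules, Bull. London Math. Soc. 16 (1984), 518--522.

\end{thebibliography}

\end{document}
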